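# Extremals for the critical Trudinger–Moser–Adams inequality on graded groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruzhansky and Yessirkegenov proved a Trudinger inequality, with an unspecified exponent, for positive Rockland operators on graded Lie groups. We show that at the optimal exponent the inequality has extremal functions, and that maximizing sequences are precompact up to translations. This holds for every graded group, every positive Rockland operator and every $1<p<\infty$, on the whole group and on bounded domains. For $p=2$ on the whole group we remove the quadratic term of the exponential. The proof also gives extremals for Adams' inequality in every order and dimension, and for the Cohn–Lu and Lam–Lu inequalities on the Heisenberg group.

## 1. Introduction

### The result

Let $G$ be a graded Lie group with identity $0$, dilations $\delta_r$ and homogeneous dimension $Q$. Fix a homogeneous norm $|\cdot|$ satisfying the triangle inequality [FR, §3.1], and put $B(x,r)=\{y:|x^{-1}y|<r\}$. Write $p'=p/(p-1)$ and $\Phi_\ell(t)=\sum_{k\ge\ell}t^k/k!$. We treat three families of operators of order $Q/p$.

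* **(A)** $G$ is arbitrary, $1<p<\infty$, and $D=\mathcal R^{Q/(\nu p)}$, where $\mathcal R$ is a positive Rockland operator of degree $\nu$.
* **(B)** $G=\mathbb R^d$ with the Euclidean norm, $m<d$ is odd, $p=d/m$, and $D=\nabla\Delta^{(m-1)/2}$. Even orders fall under (A).
* **(C)** $G=\mathbb H^d$ with the Korányi norm, $p=Q=2d+2$, and $D=\nabla$ is the horizontal gradient.

Functions are real in (B) and (C). In (A) they are complex, and they may be taken real if $\mathcal R$ has real coefficients.

In each case there is a kernel $K$, smooth away from $0$ and homogeneous of degree $-Q/p'$, such that
$$u(x)=\int\langle Du(y),K(x^{-1}y)\rangle\,dy\qquad(u\in C_c^\infty(G)).\tag{1}$$
In (A), $K(y)=\overline{k(y^{-1})}$, where $k$ is the Riesz kernel of $D^{-1}$ [FR, §4.3.4]. In (B), $K$ is a multiple of $y|y|^{m-d-1}$ [Ad]. In (C), it is a multiple of $|\nabla\log|y||^{Q-2}\nabla\log|y|$ [CL]. Define
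$$\alpha_*=|\{y:|K(y)|>1\}|^{-1}.$$

Let $\ell\ge1$ be an integer. Assume one of the following:

* $\Omega=G$, $\tau>0$ and $\ell\ge p-1$;
* $\Omega$ is nonempty, open and bounded, $\tau\ge0$, and
$$\limsup_{r\to0}r^{-Q}|B(x,r)\setminus\Omega|>0\quad\text{for all }x\in\partial\Omega.\tag{2}$$

Condition (2) holds for Lipschitz domains in $\mathbb R^d$. By the exterior ball property it also holds for $C^2$ domains in $\mathbb H^d$.

Let $W$ be the closure of $C_c^\infty(G)$ in the norm $\|Du\|_p+\|u\|_p$, and let $X$ be the closure of $C_c^\infty(\Omega)$ in $W$. With all norms taken over $G$, put
$$\|u\|^p=\|Du\|_p^p+\tau\|u\|_p^p,\qquad J(u)=\int\Phi_\ell(\alpha_*|u|^{p'}),\qquad S=\sup_{u\in X,\ \|u\|\le1}J(u).$$

**Theorem 1.**

1. $S<\infty$, and the supremum becomes infinite if $\alpha_*$ is increased.
2. Suppose $(\Omega,p,\ell)\ne(G,2,1)$. Then $S$ is attained. Every maximizing sequence has a subsequence converging in $X$, after left translations if $\Omega=G$.
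3. If $(\Omega,p,\ell)=(G,2,1)$, the conclusions of part 2 hold provided $S>\alpha_*/\tau$.

We do not decide when the condition in part 3 holds.

### Previous results and what is new

In case (A), Ruzhansky and Yessirkegenov [RY] proved that, for some $\alpha>0$,
$$\int\Phi_{\lceil p-1\rceil}(\alpha|u|^{p'})\le C\|u\|_p^p\qquad\text{whenever }\|Du\|_p\le1.$$
They showed that this is equivalent to a critical Gagliardo–Nirenberg inequality. Corollary 10 recovers both inequalities with the optimal exponent.

The sharp *inequality* is known in Euclidean space [Ad, Ru, LR, FM] and on the Heisenberg group [CL, LL]. Morpurgo and Qin [MQ] proved it, with exact growth, for Riesz-like potentials on metric measure spaces. Part 1 is within reach of their theorem and we claim no novelty for it. We prove it because we need the finer information in the proof.

As far as we know, *attainment* at the critical exponent was established in these cases:

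* The Euclidean gradient, on bounded domains [CC, Fl, Lin] and on $\mathbb R^d$ [Ru, LR, Is].
* Euclidean problems with $p=2$: bounded domains in $\mathbb R^{2m}$ [LY, DM], the whole of $\mathbb R^{2m}$ with a modified quadratic term [CLZ], and intervals [MM].
* The Laplacian with Navier conditions on balls of large dimension [OM].

Singular weights in dimension four are treated in [WZ], and the different Slobodeckij energy in [LW]. On the Heisenberg group the extremal problem is listed as open in [FMS]. The recent paper [KLMS] obtains maximizers there with a singular weight, in subcritical regimes.

The new result is part 2. Besides covering all Rockland operators, it gives extremals for:

* Adams' inequality in $W_0^{m,d/m}(\Omega)$, for all $1\le m<d$ and all bounded Lipschitz $\Omega$;
* the critical inequality for $(-\Delta)^{d/(2p)}$ on $\mathbb R^d$, for all $p\neq2$;
* the unweighted critical inequalities of Cohn–Lu, on bounded $C^2$ domains of $\mathbb H^d$, and of Lam–Lu, on $\mathbb H^d$.

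### Method

The usual method, due to Carleson and Chang, computes the concentration level and exceeds it with a test function. We never compute that level. A concentrating function consists of an outer part, a bubble, and a long neck joining them. We shorten the neck to logarithmic length about $j$, losing only $o(1/j)$ in a functional of Onofri type. Strict convexity then shows that $J$ exceeds that functional by $c/j$.

The comparison with an Onofri functional goes back to [CC]. The counting in Section 3 is a spatial analogue of the Adams–Garsia lemma [Ad]. Section 6 uses concentration-compactness [Lio] and Ishiwata's vanishing level [Is].

## 2. Preliminaries

We use the following standard facts. For case (A) see [FR, §§4.3–4.4].

**(F1)** $D$ is closed and left invariant, and $D(u\circ\delta_r)=r^{Q/p}(Du)\circ\delta_r$. By left mollification, elements of $W$ with compact support in $\Omega$ belong to $X$.

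**(F2)** $\|u(\cdot\,y)-u\|_p\to0$ as $y\to0$, uniformly on bounded subsets of $W$. In (A) this follows from the integrability of the Bessel kernel. Hence $W$ embeds compactly in $L^p_{\rm loc}$.

**(F3)** In (A), $D$ has consistent, closed, injective realizations on all $L^r$, $1<r<\infty$. It maps $C_c^\infty$ into $L^r$ for $1<r\le\infty$. If $1<q<r<\infty$, $1/q-1/r=1/p$ and $g\in L^q\cap L^r$, then $D^{-1}g=g*k$ in $L^r$. Here $g*k(x)=\int g(y)k(y^{-1}x)\,dy$.

**Notation and normalization.** For $i\in\mathbb Z$ put
$$B_i(x)=B(x,e^{-i}),\qquad B_i=B_i(0),\qquad A_i=B_i\setminus B_{i+1}.$$
After multiplying $u$, $D$ and $\tau$ by suitable constants, we assume $\alpha_*=1/p'$ throughout the proof of Theorem 1. Polar coordinates then give
$$\int_{A_i}|K|^{p'}=Q/\alpha_*=Qp'.$$
If $\Omega$ is bounded, we dilate so that $\operatorname{diam}\Omega\le1/4$. We freely translate functions together with $\Omega$; this changes neither $S$ nor any constant. We write $\operatorname{avg}_B$ for the mean over $B$, and put
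$$E(u)=e^{|u|^{p'}/p'},\qquad F=|K|^{p'-2}K,\qquad K_N=K1_{B_0\setminus B_N}.$$
For $f\in L^p$ define
$$T_if(x)=\int\langle f(y),K(x^{-1}y)-K(y)1_{G\setminus B_i}(y)\rangle\,dy,$$
$$\|f\|_*=\sup_i\|f\|_{L^p(A_i)},\qquad \omega_i(f,z)^p=\int\frac{|f(y)|^p}{1+e^i|z^{-1}y|}\,dy.$$

**Lemma 2.**

(a) On $B_i$ we have $|T_if|\le C\omega_i(f,0)+I$, where the function $I\geq 0$ satisfies
$$\operatorname{avg}_{B_i}\exp\big(c\,(I/\|f\|_{L^p(B_{i-1})})^{p'}\big)\le C.$$
In particular, $\operatorname{avg}_{B_i}\exp\big(c\,(|T_if|/\omega_i(f,0))^{p'}\big)\le C$.

(b) $\operatorname{avg}_{B_i}|T_if|\le C\sum_le^{-c|l-i|}\|f\|_{L^p(A_l)}\le C\|f\|_*$.

(c) If $f=0$ on $B_l$ and $l<i\le N$, then $|T_Nf|\le Ce^{l-i}\|f\|_*$ on $B_i$.

(d) If $N\ge0$, then $|T_Nf|\le C(\|f\|_\infty+\|f\|_p)$ on $B_0$.

*Proof.* By smoothness and homogeneity,
$$|K(x^{-1}y)-K(y)|\le C|x||y|^{-Q/p'-1}\qquad(|y|\ge2|x|).$$
Hölder's inequality on each annulus gives (c). It also gives (d), since $K$ is locally integrable.

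For (a) and (b), scale to $i=0$. On $B_0$,
$$|T_0f|\le I+C\sum_{l<0}e^l\|f\|_{L^p(A_l)},\qquad I(x)=\int_{B_{-1}}|f(y)||K(x^{-1}y)|\,dy.$$
Part (b) follows from
$$\int_{B_0}I\le C\|f\|_{L^1(B_{-1})}\le C\sum_{l\ge-1}e^{-lQ/p'}\|f\|_{L^p(A_l)}.$$
For $l<0$ we have $\|f\|_{L^p(A_l)}\le Ce^{-l/p}\omega_0(f,0)$, so the sum over $l<0$ is at most $C\omega_0(f,0)$. Young's convolution inequality gives $\|I\|_{L^q(B_0)}\le Cq^{1/p'}\|f\|_{L^p(B_{-1})}$ for $q\ge p$. Summing the exponential series proves (a). ∎

By (1) and density, for each $u\in W$ there are constants $[u]_i$, linear in $u$, with
$$u=[u]_i+T_iDu,\qquad [u]_l-[u]_i=\int_{B_i\setminus B_l}\langle Du,K\rangle\quad(i<l).\tag{3}$$
For $u\in X$, Lemma 2(b) gives
$$|[u]_0|\le C(\|Du\|_*+\tau^{1/p}\|u\|_p).\tag{4}$$
For bounded $\Omega$ this uses that $u$ vanishes on at least half of $B_0$. By (4) and Lemma 2(a), $\|\cdot\|$ is equivalent on $X$ to the norm of $W$, even when $\tau=0$.

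### The defect in Young's inequality

Put
$$b(a,\xi)=\frac{|a|^p}p+\frac{|\xi|^{p'}}{p'}-\operatorname{Re}\langle a,\xi\rangle\ge0.$$
Young's inequality and Taylor's formula give
$$|a|^p\le C\big(b(a,\xi)+|\xi|^{p'}\big),\qquad |\xi|^{p'}\le C\big(b(a,\xi)+|a|^p\big),\tag{5}$$
$$b(F+\zeta,K)\asymp(|F|+|\zeta|)^{p-2}|\zeta|^2.\tag{6}$$
For $v\in X$ and $N\ge1$ set
$$\beta_N(v)=\int b(Dv,K_N)+\frac\tau p\|v\|_p^p.$$
By (3) we have the exact identity
$$\operatorname{Re}[v]_N-\frac{\|v\|^p}p=QN+\operatorname{Re}[v]_0-\beta_N(v).\tag{7}$$
By (4) and (5),
$$\|Dv\|_*+|[v]_0|\le C(1+\beta_N(v))^{1/p}.\tag{8}$$
Since $\operatorname{Re}\langle a,\xi\rangle\ge|\xi|^{p'}/p'-b(a,\xi)$, we also have
$$\operatorname{Re}([v]_l-[v]_i)\ge Q(l-i)-\beta_N(v)\qquad(0\le i\le l\le N).\tag{9}$$

Our Onofri functional is defined by the first equality below. The second follows from (3) and (7).
$$O_{N,j}(v)=e^{-\|v\|^p/p}\int_{B_{N-j}}e^{\operatorname{Re}v}=e^{\operatorname{Re}[v]_0-\beta_N(v)}\;e^{QN}\int_{B_{N-j}}e^{\operatorname{Re}T_NDv}.\tag{10}$$

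## 3. A covering, and finiteness of $S$

Fix $u\in X$ with $\|u\|\le1$, and let $f=Du$. For $z\in G$ and $N\ge1$ put $a=|[u(z\,\cdot)]_N|$, and define the *deficit*
$$\theta(z,N)=QN-a^{p'}/p'.$$
Let $t=a^{p'-1}$. The *function associated with* $(z,N)$ is $v=t\zeta\,u(z\,\cdot)$, where $|\zeta|=1$ is chosen so that $[v]_N=ta=t^p$.

Since $\|v\|\le t$, identity (7) gives $\beta_N(v)-\operatorname{Re}[v]_0\le\theta$. Using (8), we obtain
$$\beta_N(v)\le2\theta+C,\qquad\theta\ge-C,\qquad t^p=p'(QN-\theta).\tag{11}$$
In particular, suppose $z=0$, $\lambda\ge1$, $\theta\le\lambda$ and $N\ge2\lambda$. Then $t^p\asymp N$, and (5) gives
$$N|f|^p\le C(\rho+|K_N|^{p'}),\qquad\text{where }\rho=b(Dv,K_N),\quad\int\rho\le C\lambda.\tag{12}$$

**Lemma 3.** There is $C_0\ge2$ with the following property. If $\lambda\ge1$, $\theta(z,N)\le\lambda$, $\theta(z',N')\le\lambda$ and $N,N'\ge C_0\lambda$, then
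$$|N-N'|\le C\lambda,\qquad|z^{-1}z'|\le e^{C\lambda-N}.$$

*Proof.* We may assume $N\le N'$ and $z=0$. Let $i$ be the least integer in $[0,N]$ with $|z'|\ge2e^{-i}$, and let $i=N$ if there is none. In either case $|K_N|^{p'}\le Ce^{Qi}$ on $B_i(z')$. By (12), $\int_{B_i(z')}|f|^p\le C\lambda/N$.

Apply the second inequality of (5) to the function associated with $(z',N')$. This gives
$$N'-i=\frac1{Qp'}\int_{B_i}|K_{N'}|^{p'}\le C\lambda+CN'\int_{B_i(z')}|f|^p\le C_1\lambda\frac{N'}N.$$
Take $C_0>2C_1$. Then $N'-N\le N'/2$, so $N'\le2N$, and therefore $N'-i\le2C_1\lambda$. In particular $i>0$, and the choice of $i$ gives $|z'|<2e^{1-i}$. ∎

Fix a large integer $N_0$. Let $N(x)$ be the least $N\ge N_0$ with $N\omega_N(f,x)^p\le1$. It exists wherever the maximal function of $|f|^p$ is finite, because
$$\omega_N(f,x)^p\le\int_{B(x,e^{-N/2})}|f|^p+e^{-N/2}.$$
Let $Z_N$ be a maximal $e^{-N}$-separated subset of $\{x:N(x)=N\}$. The balls $B_N(z)$, with $N\ge N_0$ and $z\in Z_N$, cover almost all of $G$. Call those with $N>N_0$ *selected*, and let $G_0$ be the union of those with $N=N_0$.

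**Lemma 4.** If $N_0$ is large enough, the following hold uniformly in $u$.

(a) Every selected ball satisfies $\operatorname{avg}_{B_N(z)}E(u)^2\le Ce^{2QN-2\theta(z,N)}$. Hence $\int_{B_N(z)}E(u)\le Ce^{-\theta(z,N)}$.

(b) $\#Z_N\le CN^{Q+1}$ for $N>N_0$. For $\lambda\ge1$, at most $C\lambda^{Q+2}$ selected balls have $\theta\le\lambda$.

(c) There is $\Lambda_0$ such that $|G_0\cap\{|u|>\Lambda\}|\le Ce^{-\Lambda^{p'}}$ for $\Lambda\ge\Lambda_0$.

*Proof.* (a) By (3) and Lemma 2(a), on $B_N(z)$ we have $|u|\le a+N^{-1/p}Y$, where $\operatorname{avg}e^{cY^{p'}}\le C$. By (11), $a^{p'-1}\le CN^{1/p}$. Thus
$$|u|^{p'}/p'\le QN-\theta+CY+CN_0^{-p'/p}Y^{p'}.$$
These constants do not depend on $N_0$, so (a) follows when $N_0$ is large.

(b) We use the following count. Let $\rho\ge0$ and $\int\rho\le M$, where $M\ge1$. An $e^{-N}$-separated set of points $z$ satisfying
$$\int\frac{\rho(y)\,dy}{1+e^N|z^{-1}y|}\ge c\tag{13}$$
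has at most $CM^{Q+1}$ elements. Indeed, each ball $B(z,2Me^{-N}/c)$ has $\rho$-mass at least $c/2$, and these balls overlap at most $CM^Q$ times.

For $z\in Z_N$ with $N>N_0$, the minimality of $N(z)$ gives $N\omega_N(f,z)^p>1/e$. The count with $\rho=N|f|^p$ shows $\#Z_N\le CN^{Q+1}$. So the levels $N<C_0\lambda$ contain at most $C\lambda^{Q+2}$ selected balls.

By Lemma 3, at most $C\lambda$ levels $N\ge C_0\lambda$ contain a ball with $\theta\le\lambda$. Fix such a level, and translate the centre of such a ball to $0$, so that (12) holds. We have
$$\int\frac{|K_N(y)|^{p'}dy}{1+e^N|z^{-1}y|}\le\Psi(\delta_{e^N}z),\qquad\Psi(x)=C\int_{|y|\ge1}\frac{|y|^{-Q}\,dy}{1+|x^{-1}y|}.$$
The function $\Psi$ vanishes at infinity, being a convolution of an $L^{r'}$ function with an $L^r$ function for any $Q<r<\infty$. So all but boundedly many $z\in Z_N$ satisfy (13) with the $\rho$ of (12). Hence $\#Z_N\le C\lambda^{Q+1}$, which proves (b).

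(c) For $z\in Z_{N_0}$ put $\mu_z=\|f\|_{L^p(B_{N_0-1}(z))}$. Then $\mu_z\le CN_0^{-1/p}$, and $\sum_z\mu_z^p\le C$ by bounded overlap. On $B_{N_0}(z)$ we have $|u|\le C(N_0)+I$, with $I$ as in Lemma 2(a). For $N_0$ large, and then $\Lambda$ large,
$$|B_{N_0}(z)\cap\{|u|>\Lambda\}|\le C\exp\big(-c(\Lambda/2\mu_z)^{p'}\big)\le C\mu_z^pe^{-\Lambda^{p'}}.$$
Sum over $z$. ∎

Parts (a) and (b) give
$$\sum_{\text{selected},\ \theta>\lambda}\ \int_{B_N(z)}E(u)\le Ce^{-\lambda/2}\qquad(\lambda\ge1).\tag{14}$$
Since $\theta\ge-C$, the sum over all selected balls is bounded. Together with (c), this gives $\int_{\{|u|>\Lambda_0\}}E(u)\le C$.

For every $\Lambda$ we also have
$$\int_{\{|u|\le\Lambda\}}\Phi_\ell(|u|^{p'}/p')\le\begin{cases}C_\Lambda\|u\|_p^p,&\Omega=G,\\ C_\Lambda\|u\|_1,&\Omega\text{ bounded.}\end{cases}\tag{15}$$
Therefore $S<\infty$.

## 4. Concentrating sequences

Call a sequence $(u_n)$ in the unit ball of $X$ *tame* if
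$$\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\int_{\{|u_n|>\Lambda\}}E(u_n)=0.$$

**Proposition 5.** Suppose $(u_n)$ is not tame. Along a subsequence there are $z_n\in G$ and $N_n\to\infty$, with associated functions $v_n$, and constants $\beta,r_0>0$, such that
$$\beta_{N_n}(v_n)\le\beta,\qquad B(z_n,r_0)\subset\Omega.$$
Moreover, for all sufficiently large $j$,
$$\limsup_{n\to\infty}\big(J(u_n)-O_{N_n,j}(v_n)\big)\le Ce^{-cj}.\tag{16}$$

*Proof.* **Choice of centres.** Fix $N_1$. By Lemma 4, the contribution to $\int_{\{|u|>\Lambda\}}E(u)$ from $G_0$ and from the selected balls of level at most $N_1$ tends to $0$ as $\Lambda\to\infty$, uniformly in $u$.

By this and (14), a sequence that is not tame has, for some $\lambda_1$ and along a subsequence, selected balls $B_{N_n}(z_n)$ with $N_n\to\infty$ and deficit at most $\lambda_1$. Write $v_n=t_n\zeta_nu_n(z_n\,\cdot)$. By (11), $\beta_{N_n}(v_n)$ is bounded and $t_n\to\infty$.

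**The centres stay inside $\Omega$.** Let $\Omega$ be bounded. For $1\le i\le N_n$, estimates (8), (9) and Lemma 2(b) give
$$\operatorname{Re}[v_n]_i\ge Qi-C,\qquad\operatorname{avg}_{B_i}|v_n-[v_n]_i|\le C.$$
Since $u_n$ vanishes outside $\Omega$, it follows that $|B_i(z_n)\setminus\Omega|\le C|B_i|/i$. So $(z_n)$ is bounded, and a subsequential limit $z$ satisfies the same estimate for every $i\ge1$. By (2), $z\in\Omega$. This provides $r_0$.

**Only one ball contributes.** If $\Omega=G$, then $\|v_n\|_p\le C$. If $\Omega$ is bounded, then $v_n$ is supported in $B_0$, and $\|v_n\|_1\le C$ by (8) and Lemma 2(b). Since $t_n\to\infty$, the integral (15) for $u_n$ tends to $0$ for each fixed $\Lambda$.

Let $\lambda\ge\max(\lambda_1,1)$. By Lemma 3, for large $n$ every selected ball with $\theta\le\lambda$ and level at least $C_0\lambda$ lies in $B(z_n,e^{C_2\lambda-N_n})$. Take $\lambda=j/C_2$. Use (14) and the first paragraph of the proof, letting $n\to\infty$ and then $\Lambda\to\infty$. We obtain
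$$\limsup_n\Big(J(u_n)-\int_{B_{N_n-j}(z_n)}E(u_n)\Big)\le Ce^{-cj}.\tag{17}$$

**Linearization.** Fix $j$ and drop the index $n$. Put $L=t^p$ and $V=v-L=T_NDv$. Then
$$E(u(z\,\cdot))=e^{L/p'+\psi_L(V)},\qquad\psi_L(V)=\frac L{p'}\big(|1+V/L|^{p'}-1\big).$$
Since $\|v\|^p\le L$, we have $e^{\operatorname{Re}v-\|v\|^p/p}\ge e^{L/p'+\operatorname{Re}V}$. Also $e^{L/p'}\le Ce^{QN}$ by (11). So (16) will follow from (17) once we show
$$\operatorname{avg}_{B_{N-j}}\big|e^{\psi_L(V)}-e^{\operatorname{Re}V}\big|\to0.\tag{18}$$

By (5), $\omega_{N-j}(Dv,0)\le C_j$. By (3) and (8), $|T_NDv-T_{N-j}Dv|\le Cj$. Lemma 2(a) now gives $\operatorname{avg}_{B_{N-j}}e^{c_j|V|^{p'}}\le C_j$, uniformly in $n$.

As $L\to\infty$, $\psi_L(V)\to\operatorname{Re}V$ uniformly for bounded $V$. Also $\psi_L(V)\le C|V|+CL^{1-p'}|V|^{p'}$. Thus both exponentials in (18) are bounded in $L^2$ of the normalized measure for large $n$, and their difference tends to $0$ in that measure. This proves (18). ∎

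## 5. Shortening the neck

### Two gluing lemmas

Let $g\in L^p$ vanish outside $B_j$. In case (A), call every such $g$ *admissible*. In cases (B) and (C), call $g$ admissible if $g=\nabla U$ for some $U\in L^p$ vanishing outside $B_j$.

**Lemma 6.** Fix $r_0>0$. For all large $j$ and every admissible $g$ vanishing outside $B_j$, there is $w\in W$, compactly supported in $B(0,r_0)$, such that
$$Dw=g+g_1,\qquad\|w\|_p+\|g_1\|_p+\|g_1\|_\infty\le Ce^{-cj}\|g\|_*.$$

*Proof.* Hölder's inequality on annuli gives
$$\|g\|_r\le C_re^{-jQ(1/r-1/p)}\|g\|_*\qquad(1\le r<p).\tag{19}$$
Fix a real $\chi\in C_c^\infty(B(0,r_0/2))$ equal to $1$ near $0$.

*Case (A).* Let $k$ be the kernel of $D^{-1}$, and put $k_0=(\chi\circ\delta_{1/e}-\chi)k\in C_c^\infty$. Then
$$(1-\chi)k=\sum_{i\ge0}e^{-iQ/p'}k_0\circ\delta_{e^{-i}},$$
with convergence in $L^r$ for $r>p'$. Since $D$ is closed,
$$\psi:=D((1-\chi)k)=\sum_{i\ge0}e^{-iQ}(Dk_0)\circ\delta_{e^{-i}}.$$
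By (F3), the last series converges in $L^r$ for every $1<r\le\infty$.

Set $w=g*(\chi k)$. For $g\in C_c^\infty$, (F3) and left invariance give $Dw=g-g*\psi$. By approximation, $w\in W$ and the same identity holds for all compactly supported $g\in L^p$. We have $\|g*\psi\|_p+\|g*\psi\|_\infty\le C\|g\|_1$. Since $\chi k\in L^s$ for $1\le s<p'$, Young's inequality gives $\|w\|_p\le C\|g\|_r$ for $r<p$ close to $p$. Now apply (19).

*Cases (B) and (C).* Sobolev's inequality gives $\|U\|_p\le C\|g\|_r$ for $r<p$ close to $p$. If $D$ has order one, let $w$ be the constant multiple of $U$ with $Dw=g$.

Otherwise let $k$ be the homogeneous fundamental solution of $\Delta^{(m-1)/2}$. Then $\Delta^{(m-1)/2}(\chi k)$ is the Dirac mass minus some $\psi\in C_c^\infty$. A constant multiple $w$ of $U*(\chi k)$ satisfies $Dw=g-g*\psi$ and $\|w\|_p\le C\|U\|_p$. Again apply (19). ∎

In cases (B) and (C) we have $F=\nabla P$ away from $0$. Here $P$ is a multiple of $\log|y|$ if $D$ has order one, and of $|y|^{1-m}$ otherwise. Fix a smooth $\eta$ with $0\le\eta\le1$, equal to $0$ on $B_1$ and to $1$ outside $B_0$. Put $\eta_i=\eta\circ\delta_{e^i}$.

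**Lemma 7.** In cases (B) and (C), let $U,\nabla U\in L^p_{\rm loc}$ and $i\in\mathbb Z$. There is a constant $a$ such that, for both $\sigma=\eta_i$ and $\sigma=1-\eta_i$,
$$\int_{A_i}b\big(F+\nabla(\sigma(U-P-a)),K\big)\le C\int_{A_{i-1}\cup A_i}b(\nabla U,K).$$

*Proof.* The scaling $h\mapsto r^{Q/p}h\circ\delta_r$ preserves $F$ and the class of gradients. So we may take $i=0$. Put $w=U-P$ and $\phi_y(t)=(|F(y)|+t)^{p-2}t^2$. These functions are increasing and uniformly doubling in $t$. By (6) and the product rule, it suffices to find $a$ with
$$\int_{A_0}\phi_y(|w-a|)\,dy\le C\int_{A_{-1}\cup A_0}\phi_y(|\nabla w|)\,dy.\tag{20}$$

In case (B), $|F|\asymp1$ on $A_0$. So $\phi_y(t)$ is comparable to the convex function $\int_0^t(1+s)^{p-2}s\,ds$. Let $a=\operatorname{avg}_{A_0}w$. Since $d\ge2$, the annulus is a connected Lipschitz domain, and
$$|w(x)-a|\le C\int_{A_0}|\nabla w(y)||x-y|^{1-d}\,dy.$$
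Jensen's inequality and Fubini's theorem give (20).

In case (C), write $y=(y',y'')\in\mathbb R^{2d}\times\mathbb R$, so that $|y|^4=|y'|^4+(y'')^2$. On $A_{-1}\cup A_0$ we have $|F|\asymp|y'|$, and hence $\phi_y(t)\asymp|y'|^{Q-2}t^2+t^Q$. We treat the two terms together by taking $(\gamma,q)=(Q-2,2)$ or $(0,Q)$. By approximation we may assume $w$ is smooth.

Let $a$ be the mean of $w$ over the connected set $\Gamma=\{1<|y'|<2,\ |y''|<1\}$. A small neighbourhood $\Gamma'$ of $\overline\Gamma$ lies in $A_{-1}\cup A_0$ and stays away from $\{y'=0\}$. The horizontal Poincaré inequality on balls [Je], applied along finitely many overlapping balls, gives
$$\int_\Gamma|w-a|^q\le C\int_{\Gamma'}|y'|^\gamma|\nabla w|^q.$$

For a unit vector $\vartheta$, the ray $s\mapsto(s\vartheta,y'')$ is horizontal, so $|\partial_sw|\le|\nabla w|$ along it. If $(r\vartheta,y'')\in A_0$, the segment $r\le s\le2$ stays in $A_{-1}\cup A_0$. Writing $w(s)$ for the values on the ray and using $r\le s$, we get
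$$r^{\gamma+2d-1}|w(r)-a|^q\le C\int_1^2|w(s)-a|^q\,ds+C\int_r^2s^{\gamma+2d-1}|\nabla w(s)|^q\,ds.$$
Integrating in $r$, $\vartheta$ and $y''$ proves (20). ∎

### The surgery

**Proposition 8.** Fix $\beta,r_0>0$. Let $j$ be large and $N\ge5j$. Suppose $B(0,r_0)\subset\Omega$, $v\in X$ and $\beta_N(v)\le\beta$. Put
$$b_i=\int_{A_i}b(Dv,K_N),\qquad\varepsilon_j=b_{j-1}+b_j+b_{N-2j-2}+b_{N-2j-1}.$$
Then there is $\tilde v\in X$ with $\beta_{4j}(\tilde v)\le C$ and
$$O_{4j,j}(\tilde v)\ge O_{N,j}(v)\exp(-C\varepsilon_j-Ce^{-cj}).$$
The constants do not depend on $v$, $N$ or $j$.

*Proof.* Let $h=Dv$, $r=e^{4j-N}$ and $h^\flat=r^{Q/p}h\circ\delta_r$. By homogeneity,
$$T_{4j}h^\flat=(T_Nh)\circ\delta_r,\qquad\int_{A_i}b(h^\flat,K_{4j})=b_{i+N-4j}\quad(i\ge0).\tag{21}$$

In case (A), define
$$H=\begin{cases}h&\text{outside }B_j,\\ F&\text{on }B_j\setminus B_{2j},\\ h^\flat&\text{on }B_{2j}.\end{cases}$$
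In cases (B) and (C), write $h=\nabla U$ and $h^\flat=\nabla U^\flat$. Let $a$ and $a'$ be the constants of Lemma 7 for $(U,j)$ and $(U^\flat,2j-1)$. Set $H=\nabla\tilde U$, where
$$\tilde U=P+a+\eta_j(U-P-a)+(1-\eta_{2j-1})(U^\flat-P-a').$$
Thus $\tilde U=U$ outside $B_j$, and $\tilde U=U^\flat+a-a'$ on $B_{2j}$. This $H$ is given by the same formula as in case (A), except on $A_j\cup A_{2j-1}$, where Lemma 7 applies.

In all cases $g=H-h$ is admissible and vanishes outside $B_j$. Since $b(F,K)=0$,
$$\int b(H,K_{4j})\le\sum_{i<j}b_i+\sum_{i\ge N-2j}b_i+C\varepsilon_j\le\int b(h,K_N)+C\varepsilon_j.$$
By (5), the quantities $\|h\|_*$, $\|h^\flat\|_*$ and $\|H\|_*$ are bounded, and $\|H\|_p^p\le Cj$.

Take $w$ and $g_1$ from Lemma 6, and put $\tilde v=v+w\in X$. Then $D\tilde v=H+g_1$. We compare the three ingredients of (10).

First, adding $g_1$ changes $\int b(H,K_{4j})$ by at most $Cj\|g_1\|_p$. Adding $w$ changes $\tau\|v\|_p^p$ by at most $C\|w\|_p$. Hence
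$$\beta_{4j}(\tilde v)\le\beta_N(v)+C\varepsilon_j+Ce^{-cj}.$$

Second, by (3) and Lemma 2(b),
$$|[\tilde v]_0-[v]_0|\le\operatorname{avg}_{B_0}\big(|w|+|T_0g|+|T_0g_1|\big)\le Ce^{-cj}.$$

Third, $H-h^\flat$ vanishes on $B_{2j}$. By Lemma 2(c) and (d),
$$|T_{4j}D\tilde v-T_{4j}h^\flat|\le Ce^{-cj}\quad\text{on }B_{3j}.$$
By (21),
$$e^{4jQ}\int_{B_{3j}}e^{\operatorname{Re}T_{4j}h^\flat}=e^{QN}\int_{B_{N-j}}e^{\operatorname{Re}T_Nh}.$$
Inserting these estimates into (10) finishes the proof. ∎

### The gain from a short neck

**Lemma 9.** Fix $\beta>0$. There is $c>0$ such that, for all large $j$ and all $v\in X$ with $\beta_{4j}(v)\le\beta$,
$$S\ge O_{4j,j}(v)+c/j.$$

*Proof.* Put $N=4j$ and $L=\|v\|^p$. By (5), $L\asymp j$. Let $u=v/\|v\|$. We have the identity
$$\frac{|u|^{p'}}{p'}=\operatorname{Re}v-\frac Lp+L\,b(1,v/L).\tag{22}$$
The last term is nonnegative. Since $b(1,\xi)\ge c\min(|\xi-1|^2,1)$, it is at least $c/j$ wherever $|v-L|\ge1$.

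By (8) and Lemma 2(b), there is $C_3$ such that, for each $i$, $|v-[v]_i|\le C_3$ on at least half of $B_i$. Fix an integer $l$ with $Ql-\beta\ge2C_3+2$, and let $j\ge l$. By (9), one of the two indices $i\in\{N-l,N\}$ satisfies $|[v]_i-L|\ge C_3+1$.

The corresponding half of $B_i$ lies in $B_{3j}$ and has measure at least $ce^{-QN}$. On it we have $|v-L|\ge1$. By (3), (7) and (8), we also have $\operatorname{Re}v-L/p\ge QN-C$ there. So (22) gives
$$\int_{B_{3j}}E(u)\ge O_{4j,j}(v)+c/j.$$

Finally, $e^t-\Phi_\ell(t)\le Ce^{t/2}$, and $\int_{B_{3j}}E(u)\le C$ by Section 3. By the Cauchy–Schwarz inequality, replacing the exponential by $\Phi_\ell$ costs at most $C|B_{3j}|^{1/2}=o(1/j)$. ∎

## 6. Proof of Theorem 1

### Sharpness

Translate so that $0\in\Omega$. Fix a large $j$ and let $N\to\infty$. In case (A), take $g=F1_{B_j\setminus B_N}$. In cases (B) and (C), take
$$g=\nabla\big((1-\eta_j)(P-a)-(1-\eta_N)(P-a')\big),$$
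where $a$ and $a'$ are values of $P$ on $A_j$ and $A_N$.

Lemma 6 gives $w_N\in X$ with $\|Dw_N-F1_{B_0\setminus B_N}\|_p+\|w_N\|_p\le C$. By (3) and (4), both $\|w_N\|^p$ and $[w_N]_N$ equal $Qp'N+o(N)$. By Lemma 2(b), $(|w_N|/\|w_N\|)^{p'}\ge Qp'N-o(N)$ on half of $B_N$. So the supremum is infinite for every exponent larger than $1/p'$. With Section 3, this proves part 1.

### Maximizing sequences are tame

Suppose a maximizing sequence is not tame, and apply Proposition 5. Fix a large integer $M$. For large $n$, the quantities $\varepsilon_j$ of Proposition 8 for $v_n$ satisfy $\sum_{j=M}^{M^2}\varepsilon_j\le4\beta$. Since $\sum_{j=M}^{M^2}1/j\ge\log M$, some $j\in[M,M^2]$ has
$$\varepsilon_j\le\frac{4\beta}{j\log M}.$$
Pass to a subsequence on which this $j$ is constant. Apply Proposition 8 and Lemma 9, and let $n\to\infty$ using (16). We get
$$S\ge(S-Ce^{-cj})\exp\Big(-\frac C{j\log M}-Ce^{-cj}\Big)+\frac cj.$$
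Thus $c\le C/\log M+Cje^{-cj}$, where $j\ge M$ and the constants do not depend on $M$. This is false for large $M$.

So every maximizing sequence $(u_n)$ is tame.

### Bounded $\Omega$

By (F2), a subsequence converges weakly in $X$ and almost everywhere to some $u$. Tameness and Vitali's theorem give $J(u)=S>0$. Then $\|u\|=1$, since otherwise a multiple of $u$ would exceed $S$. Uniform convexity gives strong convergence.

### The case $\Omega=G$

Put $S_0=\alpha_*^{p-1}/((p-1)!\,\tau)$ if $\ell=p-1$, and $S_0=0$ otherwise. The function
$$\Theta(t)=\Phi_\ell(\alpha_*t^{p'})-S_0\tau t^p$$
is nonnegative, and it is $o(t^p)$ as $t\to0$.

**Step 1: $S>S_0$.** This is clear if $\ell>p-1$, and it is assumed in part 3. It remains to treat $\ell=p-1$ with $p\ge3$. Fix $w\in C_c^\infty$ with $\|Dw\|_p=1$. Choose $r$ so that $u=\epsilon\,w\circ\delta_r$ has $\tau\|u\|_p^p=1-\epsilon^p$. Then $\|u\|=1$, and the first two terms of $\Phi_\ell$ give
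$$J(u)\ge(1-\epsilon^p)(S_0+c\,\epsilon^{p'}).$$
Since $p'<p$, this exceeds $S_0$ for small $\epsilon$.

**Step 2: profiles.** For each $l\ge1$, the set $\{|u_n|>1/l\}$ is covered, up to measure $1/l$, by a number of unit balls that does not depend on $n$. To see this, use (F2) to choose $r\le1/2$ such that
$$|u_n(x)-\operatorname{avg}_{B(x,r)}u_n|\le1/(2l)$$
outside a set of measure $1/l$. Wherever the average exceeds $1/(2l)$ in modulus, $\int_{B(x,r)}|u_n|^p\ge c_l$. So a maximal $2r$-separated set of such points has bounded size.

As $l$ varies, the centres form countably many sequences in $G$. Pass to a diagonal subsequence along which the distance between any two of them is bounded or tends to infinity. Choose one sequence $(x_n^k)_n$ from each class of sequences at bounded distance. We may assume that $u_n(x_n^k\,\cdot)\to w_k$ weakly and almost everywhere, and that $\tau\|u_n\|_p^p\to\mu\le1$.

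Put $\mu_k=\tau\|w_k\|_p^p$. Lower semicontinuity gives
$$\sum_k\mu_k\le\mu,\qquad\|Dw_k\|_p^p\le1-\mu.$$

Outside the balls belonging to a given $l$, the upper limit of $\int\Theta(|u_n|)$ tends to $0$ as $l\to\infty$. This follows from $\Theta(t)=o(t^p)$ and tameness. On the balls, Vitali's theorem applies. Hence $\limsup_n\int\Theta(|u_n|)\le\sum_k\int\Theta(|w_k|)$, that is,
$$S\le S_0\Big(\mu-\sum_k\mu_k\Big)+\sum_kJ(w_k).\tag{23}$$

**Step 3: there is exactly one profile.** Since $S>S_0$, some profile is nonzero, say $w_1$. So $\mu>0$. Dilate each nonzero $w_k$ to a function $\hat w_k$ with $\tau\|\hat w_k\|_p^p=\mu$. Dilation preserves $\|Dw_k\|_p$, so $\|\hat w_k\|\le1$, and
$$J(w_k)=\frac{\mu_k}\mu J(\hat w_k)\le\frac{\mu_k}\mu S.$$
Since $S_0<S/\mu$, inequality (23) forces $\sum_k\mu_k=\mu$ and $J(\hat w_1)=S$. Thus $S$ is attained.

A maximizer has norm one, so $\|Dw_1\|_p^p=1-\mu$. By uniform convexity, $Du_n(x_n^1\,\cdot)\to Dw_1$ strongly in $L^p$. The other centres move infinitely far from $x_n^1$, so $Dw_k=0$ for $k\ne1$. By (3), such a $w_k$ is constant, and hence zero. Therefore $\mu_1=\mu$, and $u_n(x_n^1\,\cdot)\to w_1$ in $X$. This proves parts 2 and 3. ∎

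## 7. The inequalities of Ruzhansky and Yessirkegenov

We return to the original normalization, with $\Omega=G$, $\tau=1$ and $\ell=\lceil p-1\rceil$.

**Corollary 10.** Let $u\in W$, $0<\alpha<\alpha_*$ and $a=(\alpha/\alpha_*)^{p-1}$. If $\|Du\|_p\le1$, then
$$\int\Phi_\ell(\alpha|u|^{p'})\le\frac{aS}{1-a}\|u\|_p^p.$$
For all $u\in W$ and $q\ge p$,
$$\|u\|_q\le(Cq)^{1/q}\Big(\frac q{ep'\alpha_*}\Big)^{1/p'}\|Du\|_p^{1-p/q}\|u\|_p^{p/q},$$
where $C$ does not depend on $q$. The number $\alpha_*$ cannot be increased here.

*Proof.* For the first inequality, dilate $a^{1/p}u$ so that the $p$-th power of its $L^p$ norm is $1-a$, and use the definition of $S$.

For the second, multiply and dilate so that $\|Du\|_p^p=1-1/q$ and $\|u\|_p^p=1/q$. Then $\|Du\|_p^{q-p}\|u\|_p^p\ge c/q$. Use $t^q\le t^p$ for $t\le1$, and $t^q\le(q/(ep'\alpha_*))^{q/p'}e^{\alpha_*t^{p'}}$ for $t>1$. Theorem 1 then gives $\|u\|_q^q\le C(q/(ep'\alpha_*))^{q/p'}$, as required.

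If $\alpha_*$ could be increased, summing the exponential series would contradict part 1 of Theorem 1. ∎
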